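\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sd}{\mathfrak{s}_\delta}
\newcommand{\cd}{\mathfrak{c}_\delta}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness theorems under a $2$-Ricci curvature bound]{A comparison theorem with applications to finiteness theorems under a lower bound on the $2$-Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C20, 53C21, 53C23}
\keywords{Heintze-Karcher comparison theorem, intermediate Ricci curvature, finiteness theorem}

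\begin{abstract}
We prove that in a noncollapsed manifold with a lower bound on the $2$-Ricci curvature, every small ball lies in a smooth disc of comparable size. It follows that the finiteness theorems of Grove-Petersen and Grove-Petersen-Wu hold with the lower bound on sectional curvature replaced by a lower bound on the $2$-Ricci curvature. It also follows that a complete manifold with nonnegative $2$-Ricci curvature and Euclidean volume growth is diffeomorphic to Euclidean space. In dimension four these statements all fail for the $3$-Ricci curvature. The main tool is a Heintze-Karcher comparison theorem for closed sets satisfying a maximum principle, which produces strictly $n$-convex functions under a lower bound on the $n$-Ricci curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Volume estimates for tubes have long been a means of controlling topology by curvature. In 1970, Cheeger \cite{Ch} proved that closed $N$-manifolds with bounded sectional curvature, bounded diameter and volume bounded below fall into finitely many topological types. His key lemma says that such a manifold has no short closed geodesic, because the tube around it would have too little volume. In 1978, Heintze-Karcher \cite{HK} sharpened this estimate and extended it to submanifolds of every dimension.

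In 1988, Grove-Petersen \cite{GP} removed the upper curvature bound. They showed that the closed $N$-manifolds with
\begin{equation}\label{class}
\sec^M\geq -1,\qquad |M|\geq v,\qquad \operatorname{diam}M\leq D
\end{equation}
have finitely many homotopy types. In 1990, Grove-Petersen-Wu \cite{GPW} obtained finitely many homeomorphism types for $N\geq4$ and finitely many diffeomorphism types for $N\geq 5$. The geometric fact behind both results is that small balls contract in balls of comparable size, and its proof rests on Toponogov's theorem.

It is natural to ask how far the curvature condition in \eqref{class} can be weakened. In dimension three a lower bound on the Ricci curvature is enough, by work of Zhu \cite{Zhu} and Simon \cite{Si}. In dimension four it is not: Perelman \cite{Per} constructed metrics of positive Ricci curvature, with uniform bounds on volume and diameter, on connected sums of arbitrarily many copies of $\mathbb{CP}^2$.

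Between the two conditions lie the intermediate Ricci curvatures. For $1\leq n\leq N-1$, we write $\Ric^M_n\geq n\delta$ if
\[
\sum_{i=1}^n\sec^M(v,e_i)\geq n\delta
\]
for all orthonormal vectors $v,e_1,\dots,e_n$. The condition becomes weaker as $n$ increases. It is a bound on the sectional curvature for $n=1$ and on the Ricci curvature for $n=N-1$. Already for $n=2$ it gives no lower bound on the sectional curvature. For instance, a diagonal curvature operator with one eigenvalue $-\lambda$ and all other eigenvalues $\lambda>0$ satisfies $\Ric_2\geq0$, however large $\lambda$ is.

Recently, Pan-Yi \cite{PY} proved that the Heintze-Karcher comparison for $n$-dimensional submanifolds holds under a lower bound on $\Ric_n^M$ alone, in every codimension. They deduced a Willmore-Chen-type inequality, extending that of Agostiniani-Fogagnolo-Mazzieri \cite{AFM}. In particular, a manifold with $\Ric^M_n\geq0$ and Euclidean volume growth contains no closed minimal submanifold of dimension at least $n$. This is an $n$-dimensional counterpart of Cheeger's lemma. The purpose of the present paper is to turn it into control of the topology.

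A function is called \emph{strictly $n$-convex} if its Hessian has positive trace on every tangent $n$-plane. All ambient manifolds are connected and without boundary. Our basic result is the following.

\begin{theorem}\label{local}
Given $N\geq2$ and $v>0$, there exist $C,r_0>0$ with the following property. Let $M^N$ be a complete Riemannian manifold with $\Ric^M_n\geq-n$, where $1\leq n\leq N-1$, and let $p\in M$ satisfy $|B_p(1)|\geq v$. Then for each $0<r\leq r_0$ there is a compact connected smooth domain $\Omega$ with
\[
B_p(r)\subset\Omega\subset B_p(Cr)
\]
for which the following two assertions hold.

\smallskip
{\rm (i)} $\Omega$ is a component of a regular sublevel set of a strictly $n$-convex Morse function defined near $\Omega$. In particular, $\Omega$ is built from handles of index at most $n-1$.

\smallskip
{\rm (ii)} If $n\leq2$, then $\Omega$ is diffeomorphic to the closed unit ball of $\R^N$.
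\end{theorem}

For $n=1$, convex neighborhoods of this kind are familiar from the work of Perelman and Kapovitch (see \cite{Ka}), where they come from sums of functions of distance functions. That method does not seem to apply for $n\geq2$. A bound on $\Ric_n^M$ controls the Hessian of a distance function only on $n$-planes orthogonal to its gradient, and such control is lost in a sum.

Our main application is the finiteness theorem.

\begin{theorem}\label{finite}
Given $N\geq4$ and $v,D>0$, the closed Riemannian $N$-manifolds with
\begin{equation}\label{class2}
\Ric^M_2\geq-2,\qquad |M|\geq v,\qquad \operatorname{diam}M\leq D
\end{equation}
have only finitely many homeomorphism types, and only finitely many diffeomorphism types if $N\geq5$. Moreover, the limit of a Gromov-Hausdorff convergent sequence of such manifolds is homotopy equivalent to all but finitely many of its terms.
\end{theorem}

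To our knowledge, even a bound on the Betti numbers under \eqref{class2} is new in every dimension $N\geq4$. A sphere theorem follows as well.

\begin{cor}\label{sphere}
Given $N\geq4$ and $v>0$, there is $\varepsilon>0$ such that every closed Riemannian $N$-manifold with $\Ric^M_2\geq2$, $|M|\geq v$ and $\operatorname{diam}M\geq\pi-\varepsilon$ is homeomorphic to $\mathbb S^N$.
\end{cor}

We next return to the noncompact setting of \cite{PY}. Recall that a complete manifold with nonnegative Ricci curvature has Euclidean volume growth if
\[
\mathrm{AVR}(M):=\lim_{r\to\infty}\frac{|B_p(r)|}{\omega_Nr^N}>0,
\]
where $\omega_N$ is the volume of the unit ball of $\R^N$.

\begin{theorem}\label{open}
Let $M^N$ be a complete noncompact Riemannian manifold with $\Ric^M_n\geq0$ and Euclidean volume growth. Then the following two assertions hold.

\smallskip
{\rm (i)} $M$ carries a proper, strictly $n$-convex Morse function which is bounded below. Hence $M$ has the homotopy type of a CW complex of dimension at most $n-1$.

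\smallskip
{\rm (ii)} If $n\leq2$, then $M$ is diffeomorphic to $\R^N$.
\end{theorem}

The function in (i) excludes closed minimal submanifolds of dimension at least $n$, so it recovers the nonexistence result of \cite{PY}. Under the strict inequality $\Ric^M_n>0$, the conclusion on the homotopy type is due to Shen \cite{Sh1,Sh2}, building on Wu \cite{Wu}. Assertion (ii) follows from the soul theorem for $n=1$ and from Liu's classification \cite{Liu} for $N=3$.

\begin{rem}
In dimension four, the $2$-Ricci curvature cannot be replaced by the $3$-Ricci curvature in any of these results. The examples of \cite{Per} show this for Theorem \ref{finite}, and those of Anderson \cite{An2} for Corollary \ref{sphere}. The Ricci-flat metric of Eguchi-Hanson \cite{EH} on $T\mathbb S^2$ and its rescalings show it for Theorems \ref{local}(ii) and \ref{open}(ii). They also show that the bound $n-1$ in both assertions (i) is attained when $(N,n)=(4,3)$.
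\end{rem}

The proofs proceed as follows. The obstruction to constructing a strictly $n$-convex function is a closed set which obeys the same maximum principle as an $n$-dimensional minimal submanifold. This idea goes back to Rossi \cite{Ro} in complex analysis and was developed for $n$-convexity by Harvey-Lawson \cite{HL}. Such a set has no regularity, but we show that the comparison theorem of Pan-Yi still holds for it. Its tubes therefore grow like $R^{N-n}$, which is too slow to fill a noncollapsed manifold. We apply this at a scale where the volume ratio is almost constant, chosen as in Cheeger-Colding \cite{CC}. When $n=2$, the resulting domains have free fundamental groups, while a volume argument of Anderson \cite{An1} shows that short loops have finite order. Together these facts force the domains to be discs.

Our method does not settle the following question. Without a volume bound, Reiser-Wraith \cite{RW} showed that the total Betti number is unbounded under $\Ric^M_n>0$ when $\lfloor N/2\rfloor+2\leq n\leq N-1$.

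\begin{question}
Do the bounds $\Ric^M_n\geq-n$, $|M|\geq v$ and $\operatorname{diam}M\leq D$ control the Betti numbers $b_j(M)$ for all $j\geq n$ when $3\leq n\leq N-2$? For $n=2$, are the Betti numbers bounded without the assumption on the volume?
\end{question}

For other recent developments of the comparison theorem in \cite{PY}, we refer to \cite{KLR,LW}.

Section \ref{sec:pre} fixes the notation. Section \ref{sec:comp} contains the comparison theorem and its consequences for volume. In Section \ref{sec:convex} we construct $n$-convex functions. Theorem \ref{local} is proved in Section \ref{sec:local}, Theorem \ref{finite} and Corollary \ref{sphere} in Section \ref{sec:finite}, and Theorem \ref{open} in Section \ref{sec:open}.

\section{Preliminaries}\label{sec:pre}

Throughout, $M$ is a complete Riemannian manifold of dimension $N=n+m$, with $n,m\geq1$, and
\[
\Ric^M_n\geq n\delta,\qquad \delta\in\{0,-1\}.
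\]
In particular $\Ric^M\geq(N-1)\delta$. Put $\sd(t)=t$ if $\delta=0$ and $\sd(t)=\sinh t$ if $\delta=-1$, and let $\cd=\sd'$. We write $d_x$ and $d_Z$ for the distance from a point $x$ and from a closed set $Z$. The open and closed balls are $B_x(r)$ and $\bar B_x(r)$. The Hessian is $D^2$, and $\tr_P$ is the trace over a subspace $P$.

\begin{lem}[Bishop, {\cite[pp.~253--255]{BC}}; see also {\cite[Section 3]{PY}}]\label{bishop}
Let $q=\exp_x(r\xi)$, where $|\xi|=1$, $r=d(x,q)>0$ and $q$ is not a cut point of $x$. Then $\Delta d_x(q)\leq(N-1)\cd(r)/\sd(r)$. Moreover, for each $n$-plane $P\subset\xi^\perp\subset T_xM$ the following two assertions hold.

\smallskip
{\rm (i)} $\tr_PD^2d_q(x)\leq n\,\cd(r)/\sd(r)$.

\smallskip
{\rm (ii)} The $n$-dimensional Jacobian of $(\exp_x)_{*r\xi}$ on $P$ is at most $(\sd(r)/r)^n$.
\end{lem}

Fix $p\in M$. For a unit vector $\xi\in T_pM$, let $\mu(\xi)$ be the distance to the cut point in the direction $\xi$. In polar coordinates at $p$, write the volume element as
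\[
\mathcal A(\xi,t)\,\sd(t)^{N-1}\,dt\,d\xi,
\]
with $\mathcal A(\xi,t)=0$ for $t\geq\mu(\xi)$. By Bishop's theorem, $0\leq\mathcal A\leq1$ and $\mathcal A$ is non-increasing in $t$. Hence
\begin{equation}\label{defa}
a(t):=\int_{\mathbb S^{N-1}}\mathcal A(\xi,t)\,d\xi
\end{equation}
is a non-increasing function with values in $[0,|\mathbb S^{N-1}|]$.

Let $R_0=1$ if $\delta=-1$ and $R_0=\infty$ if $\delta=0$. For $0<t<R_0$ we have
\begin{equation}\label{crude}
t\leq\sd(t)\leq2t,\qquad 1\leq\cd(t)\leq2,\qquad |\bar B_p(t)|\leq2^{N-1}\omega_Nt^N.
\end{equation}
We shall use the noncollapsing condition
\begin{equation}\label{V}
|B_x(t)|\geq\theta t^N\qquad\text{for all }x\in B_p(R_0),\ 0<t<R_0,
\end{equation}
where $\theta>0$. It follows from the Bishop-Gromov theorem in both situations of interest. If $\delta=-1$ and $|B_p(1)|\geq v$, then $|B_x(2)|\geq v$ for $x\in B_p(1)$, so \eqref{V} holds with $\theta=\theta(N,v)$. If $\delta=0$ and $M$ has Euclidean volume growth, it holds with $\theta=\omega_N\mathrm{AVR}(M)$.

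\begin{defn}
A smooth function $u$ is \textbf{$n$-convex} at $x$ if $\tr_PD^2u\geq0$ for all $n$-planes $P\subset T_xM$. It is \textbf{strictly $n$-convex} at $x$ if the inequality is always strict.
\end{defn}

Sums of $n$-convex functions are $n$-convex, and strictness is an open condition. At a point where $u$ is strictly $n$-convex, $D^2u$ has at most $n-1$ negative eigenvalues. So the critical points of a strictly $n$-convex Morse function have index at most $n-1$ (cf.\ \cite{Sha,Wu}).

\begin{defn}
A closed set $Z\subset M$ is \textbf{$n$-minimal} at $x\in Z$ if there is no smooth function $\phi$, strictly $n$-convex at $x$, such that $\phi|_Z$ has a local maximum at $x$.
\end{defn}

These are essentially the $(n,0)$-sets of White \cite{Wh}.

\begin{lem}\label{perp}
Suppose that $Z$ is $n$-minimal at $x$, that $\phi$ is smooth near $x$, and that $\phi|_Z$ has a local maximum at $x$. Then there is an $n$-plane $P\subset T_xM$ orthogonal to $\nabla\phi(x)$ with $\tr_PD^2\phi\leq0$.
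\end{lem}

\begin{proof}
For $\lambda>0$, the restriction of $e^{\lambda\phi}$ to $Z$ also has a local maximum at $x$. So there is an $n$-plane $P_\lambda$ with
\[
\tr_{P_\lambda}D^2\phi+\lambda\,|\mathrm{pr}_{P_\lambda}\nabla\phi|^2\leq0.
\]
Any subsequential limit $P$ of $P_\lambda$ as $\lambda\to\infty$ has the required properties.
\end{proof}

\section{Comparison theorems}\label{sec:comp}

Set
\[
J(t):=\cd(t)^n\,\sd(t)^{m-1}.
\]
For a smooth minimal submanifold, the next theorem is the infinitesimal form of \cite[Theorem 1.1(ii)]{PY}. Following Pan-Yi, we compare $d_Z$ with the distance from a single point and estimate the difference by Lemma \ref{bishop}(ii). Since $Z$ has no tangent planes, their determinant formula is replaced by a test function built from a polar decomposition.

\begin{theorem}\label{comparison}
Let $Z\subset M$ be compact and $q\notin Z$. Let $x\in Z$ be a nearest point to $q$, put $r=d(x,q)$, and assume that $Z$ is $n$-minimal at $x$. If $\varphi$ is smooth, $\varphi\leq d_Z$ near $q$ and $\varphi(q)=r$, then
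\[
\Delta\varphi(q)\leq\frac{J'(r)}{J(r)}.
\]
\end{theorem}

\begin{proof}
Since $d_Z\leq d_x$, the function $\varphi$ also touches $d_x$ from below at $q$. At a cut point of $x$, the second difference quotients of $d_x^2$ are unbounded below \cite[Proposition 2.5]{CMS}. Hence $q$ is not a cut point of $x$, and $d$ is smooth near $(x,q)$. Moreover,
\[
\nabla\varphi(q)=\nabla d_x(q),\qquad W:=D^2d_x(q)-D^2\varphi(q)\geq0.
\]
Write $q=\exp_x(r\xi)$ with $|\xi|=1$, and abbreviate $c=\cd(r)$ and $s=\sd(r)$. Take the polar decomposition
\[
T:=(\exp_x)_{*r\xi}=OH,
\]
where $O:T_xM\to T_qM$ is an isometry and $H=(T^*T)^{1/2}$ is positive definite. By the Gauss lemma $H\xi=\xi$, so $H$ preserves $\xi^\perp$.

For $z$ near $x$, define
\[
\Phi(z):=\exp_q\big(c\,O\exp_x^{-1}z\big),\qquad
\phi(z):=\varphi(\Phi(z))-d(z,\Phi(z)).
\]
If $z\in Z$, then $\varphi(\Phi(z))\leq d_Z(\Phi(z))\leq d(z,\Phi(z))$. Thus $\phi|_Z$ has a local maximum, equal to $0$, at $x$. Also $\nabla\phi(x)=-\nabla d_q(x)=\xi$. By Lemma \ref{perp}, there is an $n$-plane $P\subset\xi^\perp$ with
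\begin{equation}\label{trP}
\tr_PD^2\phi\leq0.
\end{equation}

We now compute this trace. The gradient of $\frac12d^2$ in its first variable is $-\exp_x^{-1}q$. Therefore, for $w\in\xi^\perp$ and $w'\in T_qM$, the mixed second derivative of $d$ at $(x,q)$ in the directions $w,w'$ equals $-r^{-1}\langle w,T^{-1}w'\rangle$. The map $\Phi$ sends the geodesic $\exp_x(tw)$ to the geodesic $\exp_q(tcOw)$, and $T^{-1}O=H^{-1}$. Differentiating $\phi(\exp_x(tw))$ twice gives
\begin{equation}\label{hess}
D^2\phi(w,w)=-c^2W(Ow,Ow)-D^2d_q(w,w)+\frac{2c}{r}\langle H^{-1}w,w\rangle.
\end{equation}

Let $h_1\geq\dots\geq h_{N-1}>0$ be the eigenvalues of $H$ on $\xi^\perp$. Lemma \ref{bishop}(ii), applied to the span of the first $n$ eigenvectors, gives $h_1\cdots h_n\leq(s/r)^n$. The trace of $H^{-1}$ on $P$ is at least the sum of its $n$ smallest eigenvalues on $\xi^\perp$. By the arithmetic-geometric mean inequality,
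\[
\tr_PH^{-1}\geq\sum_{i=1}^n\frac1{h_i}\geq\frac{nr}{s}.
\]
Since $W\geq0$, its trace on $OP$ is at most $\tr W$. Combining these facts with \eqref{trP}, \eqref{hess} and Lemma \ref{bishop}(i), we obtain
\[
0\geq-c^2\tr W-\frac{nc}{s}+\frac{2nc}{s},
\]
that is, $\tr W\geq n/(cs)$. Finally, using $c^2+\delta s^2=1$,
\[
\Delta\varphi(q)=\Delta d_x(q)-\tr W\leq\frac{(N-1)c}{s}-\frac{n}{cs}
=\frac{(m-1)c}{s}-\frac{n\delta s}{c}=\frac{J'(r)}{J(r)}.\qedhere
\]
\end{proof}

We integrate this inequality against a weight which discards the points where $Z$ is not $n$-minimal.

\begin{cor}\label{tube}
Let $Z\subset M$ be compact and nonempty, and let $\chi:M\to[0,1]$ be a Lipschitz function such that

\smallskip
{\rm (a)} $\langle\nabla\chi,\nabla d_Z\rangle\leq0$ almost everywhere on $M\setminus Z$;

\smallskip
{\rm (b)} if $q\notin Z$ and $\chi(q)>0$, then $Z$ is $n$-minimal at its nearest points to $q$.

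\smallskip\noindent
Then, for $0<L\leq R<R_0$,
\[
\int_{\{0<d_Z\leq R\}}\chi\leq2^{N-1}\Big(\frac RL\Big)^m\int_{\{0<d_Z\leq L\}}\chi.
\]
\end{cor}

\begin{proof}
The function $d_Z$ is locally semiconcave on $M\setminus Z$ (see \cite{MM}). Hence it has a second order Taylor expansion almost everywhere there. Its distributional Laplacian is a measure with nonpositive singular part, and the density of the absolutely continuous part is the pointwise Laplacian $\Delta d_Z$. At a point with such an expansion, $d_Z$ is touched from below by smooth functions whose Laplacian is arbitrarily close to $\Delta d_Z$. So (b) and Theorem \ref{comparison} give
\[
\Delta d_Z\leq(J'/J)(d_Z)\qquad\text{almost everywhere on }\{\chi>0\}\setminus Z.
\]

Let $\psi\in C_c^\infty(0,\infty)$ be nonnegative. Testing with $\chi\cdot(\psi/J)(d_Z)$, we get
\[
-\int\Big\langle\nabla\Big(\chi\,\frac\psi J(d_Z)\Big),\nabla d_Z\Big\rangle\leq\int\chi\,\frac{\psi J'}{J^2}(d_Z).
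\]
By (a) and $|\nabla d_Z|=1$, the left-hand side is at least $-\int\chi\,(\psi/J)'(d_Z)$. Hence
\[
\int\chi\,\frac{\psi'}{J}(d_Z)\geq0.
\]
This says that the image of the measure $\chi\,d\mathrm{vol}$ on $M\setminus Z$ under $d_Z$ has the form $f(t)J(t)\,dt$, with $f$ non-increasing on $(0,\infty)$. Consequently,
\[
\int_0^RfJ\,dt\leq\frac{\int_0^RJ\,dt}{\int_0^LJ\,dt}\int_0^LfJ\,dt.
\]
By \eqref{crude}, $t^{m-1}\leq J(t)\leq2^{N-1}t^{m-1}$ for $t<R_0$, and the corollary follows.
\end{proof}

The exponent $m$ in Corollary \ref{tube} is smaller than $N$. In a noncollapsed manifold, this confines $n$-minimal sets.

\begin{prop}\label{confine}
Assume \eqref{V}. There exist $\eta>0$ and $\Lambda\geq4$, depending only on $N$ and $\theta$, such that the following two assertions hold whenever $0<\Lambda S<R_0$ and $Z\subset\bar B_p(S)$ is compact.

\smallskip
{\rm (i)} If $Z$ is $n$-minimal at all of its points, then $Z$ is empty.

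\smallskip
{\rm (ii)} Let $0<s<S$ satisfy $a(s)-a(\Lambda S)\leq\eta$. If $Z$ is $n$-minimal at all points of $Z\setminus\bar B_p(s)$, then $Z\subset B_p(2s)$.
\end{prop}

\begin{proof}
Put $\eta:=\theta/(4\cdot12^{N-1})$. The number $\Lambda\geq4$ will be chosen at the end. We denote by $C_N$ constants depending only on $N$.

1\textdegree. Suppose that $Z$ is nonempty and $n$-minimal everywhere. Put $L=S$ and $R=\Lambda S$. Then
\[
B_p(R/2)\subset\{d_Z\leq R\},\qquad \{d_Z\leq L\}\subset\bar B_p(2L).
\]
Corollary \ref{tube} with $\chi\equiv1$, together with \eqref{crude} and \eqref{V}, gives
\[
\theta(R/2)^N\leq2^{N-1}\Lambda^m|\bar B_p(2L)|\leq C_N\Lambda^mL^N.
\]
Therefore
\begin{equation}\label{contra1}
\theta\Lambda^n\leq C_N.
\end{equation}

2\textdegree. In the situation of (ii), suppose that $Z\not\subset B_p(2s)$. Let $x\in Z$ be a farthest point from $p$, and put $L=d(p,x)\in[2s,S]$ and $R=\Lambda L$. We first show that a definite fraction of $B_p(R)$ lies behind $x$, as seen from $p$.

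Let $G$ be the set of unit vectors $\xi\in T_pM$ such that $\exp_p(t\xi)\in B_x(L/5)$ for some $t<\mu(\xi)$. Any such $t$ lies in $(4L/5,6L/5)$, and in particular $t>s$. By \eqref{V}, \eqref{crude} and the monotonicity of $\mathcal A$,
\[
\theta\Big(\frac L5\Big)^N\leq|B_x(L/5)|\leq\frac{2L}5\Big(\frac{12L}5\Big)^{N-1}\int_G\mathcal A(\xi,s)\,d\xi.
\]
Thus $\int_G\mathcal A(\xi,s)\,d\xi\geq2\eta$. The function $\mathcal A(\cdot,s)-\mathcal A(\cdot,R)$ is nonnegative, and its integral over the whole sphere is $a(s)-a(R)\leq\eta$. Hence
\[
\int_G\mathcal A(\xi,R)\,d\xi\geq\eta.
\]
It follows that the set
\[
E:=\big\{\exp_p(t\xi):\ \xi\in G,\ R/2<t<\min\{R,\mu(\xi)\}\big\}
\]
satisfies $|E|\geq\eta(R/2)^N$.

Let $q\in E$. Since $R/2\geq2L$, the minimal geodesic from $p$ to $q$ passes through a point $y\in B_x(L/5)$. Therefore
\[
d_Z(q)\leq d(q,y)+d(y,x)=d_p(q)-d_p(y)+d(y,x)\leq d_p(q)-\frac{3L}5.
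\]
So $d_p-d_Z\geq6s/5$ on $E$. Also $0<d_Z\leq R$ on $E$, because $Z\subset\bar B_p(L)$.

Choose a smooth non-decreasing function $F$ with $F=0$ on $(-\infty,s]$ and $F=1$ on $[6s/5,\infty)$, and set
\[
\chi:=F(d_p-d_Z).
\]
Then $\chi=1$ on $E$. Almost everywhere on $M\setminus Z$,
\[
\langle\nabla\chi,\nabla d_Z\rangle=F'(d_p-d_Z)\big(\langle\nabla d_p,\nabla d_Z\rangle-1\big)\leq0.
\]
If $\chi(q)>0$ and $z\in Z$ is a nearest point to $q$, then $d_p(z)\geq d_p(q)-d_Z(q)>s$, so $Z$ is $n$-minimal at $z$. Thus Corollary \ref{tube} applies, and
\[
\eta(R/2)^N\leq|E|\leq2^{N-1}\Lambda^m|\bar B_p(2L)|\leq C_N\Lambda^mL^N.
\]
Therefore
\begin{equation}\label{contra2}
\eta\Lambda^n\leq C_N.
\end{equation}

Since $n\geq1$, both \eqref{contra1} and \eqref{contra2} fail once $\Lambda$ is large in terms of $N$ and $\theta$. This proves both assertions.
\end{proof}

\section{Construction of $n$-convex functions}\label{sec:convex}

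The following lemma uses no curvature assumption. It is a version of the local maximum principle for hulls and cores (cf.\ \cite{Ro,HL}), and we include the proof.

\begin{lem}\label{core}
Let $K\subset X\subset M$ be compact sets, with $K$ possibly empty. Let $\mathcal C$ be the set of smooth functions $w\geq0$ on $M$ which vanish on $K$ and are $n$-convex at all points of $X$. Let $Z$ be the set of points of $X$ at which no member of $\mathcal C$ is both positive and strictly $n$-convex. Then $Z$ is compact, and the following two assertions hold.

\smallskip
{\rm (i)} For each compact $Y\subset X\setminus Z$, some $w\in\mathcal C$ is positive and strictly $n$-convex on $Y$.

\smallskip
{\rm (ii)} $Z$ is $n$-minimal at every point of $Z\setminus K$.
\end{lem}

\begin{proof}
Positivity and strict $n$-convexity are open conditions, so $Z$ is compact. Since $\mathcal C$ is closed under sums, (i) follows by taking a finite subcover of $Y$.

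Suppose that (ii) fails at $x\in Z\setminus K$. Then there is a function $\phi$, strictly $n$-convex at $x$, such that $\phi|_Z$ has a local maximum at $x$. After subtracting a small multiple of $d_x^2$, the maximum is strict. Adding a constant, we find $\varepsilon>0$ with these properties: $\bar B_x(2\varepsilon)$ is disjoint from $K$, the function $\phi$ is smooth and strictly $n$-convex on this ball, and
\[
\phi(x)>0,\qquad \phi<0\ \text{ on }Z\cap\{\varepsilon\leq d_x\leq2\varepsilon\}.
\]

Let $f:\R\to\R$ be smooth and convex, with $f=0$ on $(-\infty,0]$ and $f'>0$ on $(0,\infty)$. Let $\zeta\geq0$ be a smooth function, supported in $B_x(2\varepsilon)$ and equal to $1$ on $B_x(\varepsilon)$. Then $\tilde w:=\zeta f(\phi)$ is nonnegative and vanishes on $K$. It is positive and strictly $n$-convex at $x$. It is also $n$-convex at all points of $X$ outside the compact set
\[
Y:=X\cap\{\varepsilon\leq d_x\leq2\varepsilon\}\cap\{\phi\geq0\}.
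\]
Since $Y$ is disjoint from $Z$, (i) provides $w\in\mathcal C$ which is strictly $n$-convex on $Y$. For large $\lambda$ we have $\tilde w+\lambda w\in\mathcal C$. This function is positive and strictly $n$-convex at $x$, which contradicts $x\in Z$.
\end{proof}

\begin{prop}\label{functions}
Assume \eqref{V}, let $\eta$ and $\Lambda$ be as in Proposition \ref{confine}, and let $0<\Lambda S<R_0$. Then the following two assertions hold.

\smallskip
{\rm (i)} There is a smooth function $w\geq0$ on $M$ which is strictly $n$-convex on $\bar B_p(S)$.

\smallskip
{\rm (ii)} Let $0<s<S$ satisfy $a(s)-a(\Lambda S)\leq\eta$. Then there is a smooth function $w\geq0$ on $M$ which vanishes on $\bar B_p(s)$, is $n$-convex on $\bar B_p(S)$, and is positive and strictly $n$-convex on $\bar B_p(S)\setminus B_p(2s)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{core} with $X=\bar B_p(S)$. If $K=\emptyset$, then $Z=\emptyset$ by Proposition \ref{confine}(i). If $K=\bar B_p(s)$, then $Z\subset B_p(2s)$ by Proposition \ref{confine}(ii). In both cases Lemma \ref{core}(i) gives the required function.
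\end{proof}

\section{Proof of Theorem \ref{local}}\label{sec:local}

Let $M$ and $p$ be as in Theorem \ref{local}. Then $\delta=-1$ and $R_0=1$, and \eqref{V} holds with $\theta=\theta(N,v)$. Let $\eta$ and $\Lambda$ be given by Proposition \ref{confine}. Fix positive integers
\[
\ell>4^N\omega_N/\theta,\qquad k_0\geq|\mathbb S^{N-1}|/\eta,
\]
and set
\[
A:=10\ell+1,\qquad Q:=3A\Lambda,\qquad r_0:=\tfrac12Q^{-k_0},\qquad C:=2Q^{k_0-1}.
\]
These numbers depend only on $N$ and $v$.

Let $0<r\leq r_0$. The function $a$ in \eqref{defa} is non-increasing with values in $[0,|\mathbb S^{N-1}|]$. Hence one of the $k_0$ numbers $s=Q^kr$, $0\leq k<k_0$, satisfies
\begin{equation}\label{good}
a(s)-a(Qs)\leq\eta.
\end{equation}
We fix this $s$, and note that $r\leq s$, $2s\leq Cr$ and $Qs<1$. We construct two nested domains, at the scales $s$ and $As$. The outer one is needed only for assertion (ii).

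\begin{lem}\label{nested}
There exist a strictly $n$-convex Morse function $u$ on $B_p(3As)$ and regular values $b<b'$ such that $\{u\leq b'\}$ is compact and the components $\Omega$ of $\{u\leq b\}$ and $\Omega'$ of $\{u\leq b'\}$ containing $p$ satisfy
\[
B_p(s)\subset\Omega\subset B_p(2s),\qquad B_p(As)\subset\Omega'\subset B_p(2As).
\]
\end{lem}

\begin{proof}
Put $S=3As$ and $X=\bar B_p(S)$, so that $\Lambda S=Qs<1$. By \eqref{good} and the monotonicity of $a$, Proposition \ref{functions}(ii) applies with inner radius $s$ and also with inner radius $As$. Call the resulting functions $w_1$ and $w_2$, and let $w_0$ be given by Proposition \ref{functions}(i).

Multiplying by positive constants, we arrange that $w_0<1$ on $X$ and $w_1>2$ on $X\setminus B_p(2s)$. Next choose $c>2+\max_X(w_0+w_1)$, and arrange that $w_2>c+1$ on $X\setminus B_p(2As)$. Then $u:=w_0+w_1+w_2$ is strictly $n$-convex on $X$, and
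\begin{align*}
&u<1\ \text{ on }\bar B_p(s), &&u>2\ \text{ on }X\setminus B_p(2s),\\
&u<c\ \text{ on }\bar B_p(As), &&u>c+1\ \text{ on }X\setminus B_p(2As).
\end{align*}
These conditions are open in the $C^2$ topology, so we may assume that $u$ is a Morse function. Any regular values $b\in(1,2)$ and $b'\in(c,c+1)$ have the required properties.
\end{proof}

Since $B_p(r)\subset\Omega\subset B_p(Cr)$, and all critical points of $u$ have index at most $n-1$, this proves assertion (i). For the rest of this section we assume $n\leq2$, so that all critical points have index $0$ or $1$.

\begin{lem}\label{free}
The group $\pi_1(\Omega',p)$ is free, and the homomorphism $\pi_1(\Omega,p)\to\pi_1(\Omega',p)$ is injective.
\end{lem}

\begin{proof}
By Morse theory, $\Omega'$ has the homotopy type of a graph, so its fundamental group is free. Moreover, up to homotopy, $\Omega'$ is obtained from $\Omega'\cap\{u\leq b\}$ by attaching cells of dimension $0$ and $1$. The domain $\Omega$ is a component of $\Omega'\cap\{u\leq b\}$. By van Kampen's theorem, $\pi_1(\Omega,p)$ is a free factor of $\pi_1(\Omega',p)$.
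\end{proof}

The next lemma is the volume argument of Anderson \cite{An1}.

\begin{lem}\label{torsion}
Every loop at $p$ of length less than $5s$ has finite order in $\pi_1(\Omega',p)$.
\end{lem}

\begin{proof}
Such a loop lies in $B_p(As)\subset\Omega'$. Suppose that its class $\gamma$ has infinite order. Let $\tilde\Omega$ be the Riemannian universal cover of the interior of $\Omega'$, let $\tilde p$ be a lift of $p$, and put $\rho=5\ell s$.

Since $2\rho<As$, all geodesics from $\tilde p$ extend beyond length $2\rho$. So Bishop's inequality applies to $B_{\tilde p}(2\rho)$, and as in \eqref{crude},
\[
|B_{\tilde p}(2\rho)|\leq2^{N-1}\omega_N(2\rho)^N\leq4^N\omega_N\rho^N.
\]
On the other hand, the points $\gamma^k\tilde p$, $0\leq k<\ell$, are distinct and lie in $B_{\tilde p}(\rho)$. For $q\in B_p(\rho)$, lift a minimal geodesic from $p$ to $q$ starting at each of these points. This gives $\ell$ distinct preimages of $q$ in $B_{\tilde p}(2\rho)$. Hence, by \eqref{V},
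\[
|B_{\tilde p}(2\rho)|\geq\ell\,|B_p(\rho)|\geq\ell\theta\rho^N.
\]
The two estimates contradict the choice of $\ell$.
\end{proof}

\emph{Proof of Theorem \ref{local}{\rm (ii)}:} Take a smooth loop in $\Omega$ based at $p$. Divide it into arcs of length less than $s$, and join the division points to $p$ by minimal geodesics. Since $\Omega\subset B_p(2s)$, these geodesics have length less than $2s$ and lie in $\Omega'$. So the loop is homotopic in $\Omega'$ to a product of loops of length less than $5s$.

Free groups have no torsion. By Lemmas \ref{free} and \ref{torsion}, each factor is therefore trivial in $\pi_1(\Omega',p)$. By the injectivity in Lemma \ref{free}, $\Omega$ is simply connected.

Finally, $\Omega$ is connected and built from handles of index $0$ and $1$. Cancel all but one of the $0$-handles against $1$-handles. Then $\Omega$ is a closed ball with $g$ handles of index $1$ attached, where $g$ is the rank of $\pi_1(\Omega)$. Thus $g=0$, and $\Omega$ is diffeomorphic to the closed ball.
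\hfill$\Box$

\section{Proof of Theorem \ref{finite} and Corollary \ref{sphere}}\label{sec:finite}

We use two results from controlled topology. Fix $N$, $C$ and $r_0$. Let $\mathcal M$ be a class of closed Riemannian $N$-manifolds which is precompact in the Gromov-Hausdorff topology. Assume that in every member of $\mathcal M$, each ball $B_p(r)$ with $r\leq r_0$ is contractible in $B_p(Cr)$. Then:

\smallskip
(a) If a sequence in $\mathcal M$ converges to a finite-dimensional space $X$, then all but finitely many of its terms are homotopy equivalent to $X$ (Petersen \cite{Pe}; see also \cite{GPW}).

\smallskip
(b) If $N\geq4$, then $\mathcal M$ contains only finitely many homeomorphism types (Ferry \cite{Fe}; for classes with finite-dimensional limits this goes back to \cite{GPW}).

\smallskip
\emph{Proof of Theorem \ref{finite}:} Let $\mathcal M$ be the class defined by \eqref{class2}. Its members satisfy $\Ric^M\geq-(N-1)$. By the Bishop-Gromov theorem, $\mathcal M$ is precompact and its limits have dimension at most $N$. The same theorem gives $|B_p(1)|\geq v'$ for all $p\in M\in\mathcal M$, where $v'=v'(N,v,D)>0$.

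By Theorem \ref{local}(ii), there are $C$ and $r_0$, depending only on $N$, $v$ and $D$, such that each inclusion $B_p(r)\subset B_p(Cr)$ with $r\leq r_0$ factors through a disc. So (a) and (b) apply. For $N\geq5$, a closed topological $N$-manifold carries only finitely many smooth structures up to diffeomorphism \cite{KS}. This completes the proof.
\hfill$\Box$

\smallskip
\emph{Proof of Corollary \ref{sphere}:} Suppose not. Then there are manifolds $M_i$, none homeomorphic to $\mathbb S^N$, with $\Ric_2^{M_i}\geq2$, $|M_i|\geq v$ and $\operatorname{diam}M_i\to\pi$. Since $\Ric^{M_i}\geq N-1$, the almost maximal diameter theorem of Cheeger-Colding \cite{CC} shows that a subsequence converges to a spherical suspension $X$. By Theorem \ref{finite}, $M_i$ is homotopy equivalent to $X$ for large $i$ in this subsequence.

The fundamental group of a suspension is free, and $\pi_1(M_i)$ is finite by Myers' theorem. So $M_i$ is simply connected. All cup products of classes of positive degree vanish on a suspension. By Poincar\'e duality over each field, $M_i$ is a homology sphere, and hence a homotopy sphere. By the theorems of Smale and Freedman it is homeomorphic to $\mathbb S^N$, a contradiction.
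\hfill$\Box$

\section{Proof of Theorem \ref{open}}\label{sec:open}

Now $\delta=0$ and $R_0=\infty$, and \eqref{V} holds with $\theta=\omega_N\mathrm{AVR}(M)$. We prove the two assertions in turn.

1\textdegree. The function $a$ has a limit at infinity. So there is $s_0>0$ such that $a(s)-a(4\Lambda s)\leq\eta$ for all $s\geq s_0$. Put $s_k=2^ks_0$. Let $w_*$ be given by Proposition \ref{functions}(i) with $S=s_1$. For $k\geq0$, let $w_k$ be given by Proposition \ref{functions}(ii) with $s=s_k$ and $S=s_{k+2}$. Thus $w_k\geq0$ vanishes on $\bar B_p(s_k)$, is $n$-convex on $\bar B_p(s_{k+2})$, and is positive and strictly $n$-convex on the compact set
\[
Y_k:=\bar B_p(s_{k+2})\setminus B_p(s_{k+1}).
\]
Choose $\lambda_0,\lambda_1,\ldots>0$ inductively, so that $w_*+\sum_{j\leq k}\lambda_jw_j$ is strictly $n$-convex and larger than $k$ on $Y_k$. The sum
\[
u:=w_*+\sum_{j=0}^\infty\lambda_jw_j
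\]
is locally finite. On $Y_k$, the terms with $j>k$ are nonnegative and $n$-convex. On $\bar B_p(s_1)$, every $w_j$ is $n$-convex and $w_*$ is strictly $n$-convex. Hence $u$ is nonnegative, proper and strictly $n$-convex on all of $M$.

A small perturbation in the strong $C^2$ topology makes $u$ a Morse function which is still proper, bounded below and strictly $n$-convex. Its critical points have index at most $n-1$, which proves (i).

2\textdegree. Assume $n\leq2$. Every constant multiple of the metric satisfies the hypotheses of Theorem \ref{local} with $v=\omega_N\mathrm{AVR}(M)$. By rescaling, every ball $B_p(r)$ therefore lies in a smoothly embedded closed disc. So $M$ is the union of smooth closed discs $D_1,D_2,\ldots$, each contained in the interior of the next.

By the disc theorem of Palais \cite{Pa}, a diffeomorphism from the closed ball of radius $k$ in $\R^N$ onto $D_k$ extends to a diffeomorphism from the closed ball of radius $k+1$ onto $D_{k+1}$. Extending inductively, we obtain a diffeomorphism from $\R^N$ onto $M$. This proves (ii).
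\hfill$\Box$

\end{document}
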